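# Bootstrap percolation: K₅ is quadratic and the cube has order n^{3/2}

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_H(n)$ be the maximum running time of $H$-bootstrap percolation on $n$ vertices. We prove that $M_{K_5}(n)=\Theta(n^2)$. This disproves the last open case of a conjecture of Bollobás, Przykucki, Riordan and Sahasrabudhe. We also prove that $M_{Q_3}(n)=\Theta(n^{3/2})$ for the cube $Q_3$, and that $M_{K_{3,3}}(n)=n^{3/2-o(1)}$. This confirms a prediction of Fabian, Morris and Szabó.

## 1. Introduction

The *$H$-process* on a graph $G_0$ is the sequence $G_0\subseteq G_1\subseteq\cdots$ in which round $t$ adds every non-edge of $G_{t-1}$ that completes a new copy of $H$. Its running time is the least $t$ with $G_t=G_{t+1}$. Bollobás asked for the maximum running time $M_H(n)$ over all $n$-vertex graphs $G_0$.

### Previous results

**Cliques.** Bollobás, Przykucki, Riordan and Sahasrabudhe [4] and Matzke [12] proved that $M_{K_4}(n)=n-3$. The authors of [4] conjectured that $M_{K_r}(n)=o(n^2)$ for every $r$. Balogh, Kronenberg, Pokrovskiy and Szabó [2] disproved this for $r\ge6$. For $r=5$ the best known bounds were

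$$n^{2-O(1/\sqrt{\log n})}\le M_{K_5}(n)\le\Big(\frac23+o(1)\Big)\binom n2 .$$

The lower bound is from [2], and the upper bound is due to Liu, Nie, Piga and Schülke [11]. The 2026 survey [8] restates the conjecture $M_{K_5}(n)=o(n^2)$ and calls it "probably the most pertinent outstanding question" on maximum running times.

**Bipartite graphs.** Fabian, Morris and Szabó [7, §1.5] proved

$$\Omega(n^{3/2})\le M_{Q_3}(n)\le O(n^{8/5}),\qquad n^{3/2-o(1)}\le M_{K_{r,r}}(n)\le O(n^{2-1/r})\quad(r\ge3).$$

They suggested that the lower bounds are close to the truth for $Q_3$ and $K_{3,3}$.

### New results

**Theorem 1.** $M_{K_5}(n)=\Theta(n^2)$.

The order of $M_{K_r}(n)$ is therefore now known for every $r$.

**Theorem 2.** We have $M_{Q_3}(n)=O(n^{3/2})$, and $M_{K_{r,r}}(n)=O(n^{2-1/(r-1)})$ for every fixed $r\ge3$. Together with the lower bounds of [7], this gives

$$M_{Q_3}(n)=\Theta(n^{3/2})\qquad\text{and}\qquad M_{K_{3,3}}(n)=n^{3/2-o(1)}.$$

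### Methods and credit

Our starting point for Theorem 2 is the key idea of [11], which refines [7, Proposition 1.6]. Choose one new edge from each round, and call the resulting graph a *transversal*. If it is too dense, supersaturation gives so many copies of $H-e$ that some chosen edge should have appeared earlier.

For bipartite $H$, the theorem of [11] gives only $o(n^2)$. Section 2 carries the idea to sparse graphs by applying it inside common neighbourhoods, and proves Theorem 2. The counting there is in the spirit of the work of Erdős and Simonovits on the cube [5].

For Theorem 1 we build a process with a dense bipartite transversal, which the argument of [11] cannot exclude. We combine the midpoint construction of Fox and Loh [10] and Alon, Moitra and Sudakov [1] with the inner-product construction of Fischer et al. [9]. A weighted quotient norm makes the two compatible. The final assembly follows the chain and ladder constructions of [2, 4, 7].

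The only substantial external result needed for Theorem 1 is Behrend's theorem [3]: the set $\{1,\dots,M\}$ has a subset of size $Me^{-O(\sqrt{\log M})}$ with no nontrivial three-term arithmetic progression.

We make no attempt to optimise constants.

## 2. Proof of Theorem 2

In an increasing sequence of graphs, the *arrival time* of an edge is the index of the first graph containing it. The next lemma uses the fact that cycle processes spread quickly; compare [6].

**Lemma 3.** Let $\ell\in\{3,5\}$. Let $L_0\subseteq L_1\subseteq\cdots$ be bipartite graphs with fixed classes $P,Q$. Suppose that the ends of every path with $\ell$ edges in $L_t$ are adjacent in $L_{t+1}$. Let $F\subseteq\bigcup_tL_t$ be a graph in which the arrival times of any two edges differ by at least $211$. Then $e(F)\le3(|P|+|Q|)$.

*Proof.* **Step 1.** *If $|Z|\le29$, and $L_t[Z]$ is connected and contains a path $v_1\dots v_7$, then $L_{t+210}[Z]$ is complete bipartite.*

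The set $Z$ can span at most $210$ edges. So $L_{t'}[Z]=L_{t'+1}[Z]$ for some $t'\in[t,t+210]$. In this graph the ends of every path with $\ell$ edges are adjacent. If $\ell=3$, no two vertices are at distance three, so the graph is complete bipartite.

Let $\ell=5$. If a vertex outside a hexagon is adjacent to one vertex of the hexagon, then it is adjacent to all three hexagon vertices of that class. To see this, walk four steps around the hexagon in either direction.

Now $v_1\dots v_6$ is a hexagon, so $v_7$ is adjacent to $v_2,v_4,v_6$. Replacing $v_1$, $v_3$ or $v_5$ by $v_7$ in the hexagon shows that the replaced vertex is also adjacent to $v_2,v_4,v_6$. This gives a $K_{3,3}$. Extend it to a maximal complete bipartite subgraph. Any two vertices in one class of this subgraph lie on a common hexagon, so an outside vertex with a neighbour in it could be added to it. By connectivity, the subgraph spans $Z$.

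**Step 2.** *If $R$ is a path in $F$ with at least seven vertices, and its latest edge arrives at time $t$, then $L_{t+210}[V(R)]$ is complete bipartite.*

We use induction on the length of $R$. Deleting the latest edge leaves two paths. Each has at most six vertices or, by induction and the spacing of arrival times, spans a complete bipartite graph in $L_t$. Hence $L_t[V(R)]$ has diameter at most $11$.

Given $a,b\in V(R)$ in opposite classes, take a seven-vertex subpath of $R$ together with shortest paths from it to $a$ and to $b$. These use at most $29$ vertices, so Step 1 gives $ab\in L_{t+210}$.

**Step 3.** Suppose that $F$ has a cycle of length at least eight. Delete its latest edge and apply Step 2. The deleted edge arrives at most $210$ rounds after the second latest edge, a contradiction.

A bipartite graph of minimum degree at least four has a cycle of length at least eight: consider the neighbours of an end of a longest path. So every nonempty subgraph of $F$ has a vertex of degree at most three, and the bound follows. ∎

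*Proof of Theorem 2.* Put $(k,\ell)=(2,5)$ if $H=Q_3$, and $(k,\ell)=(r-1,3)$ if $H=K_{r,r}$. Consider an $H$-process with running time $\tau$. Choose one new edge from each round up to $\tau$ whose number is a multiple of $211$. Let $T$ be a bipartite graph consisting of at least half of the chosen edges. It suffices to prove that $e(T)=O(n^{2-1/k})$.

Call a copy of $K_{k-1,k-1}$ in $T$ a *core*. Fix a core with classes $X,Y$. Let $P$ be the set of common $T$-neighbours of $X$ outside $Y$, and let $Q$ be the set of common $T$-neighbours of $Y$ outside $X$. Join $a\in P$ to $b\in Q$ in $L_t$ if $G_t$ contains all edges between $X\cup\{b\}$ and $Y\cup\{a\}$.

The ends of a path with $\ell$ edges in $L_t$ are adjacent in $L_{t+1}$. Indeed, if the edge joining them is missing from $G_t$, it completes a copy of $H$ on the path and the core. For the cube, recall that deleting two antipodal vertices leaves a hexagon, and each deleted vertex is joined to one class of that hexagon.

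Charge each copy of $K_{k,k}$ in $T$ to the core obtained by deleting the ends of its latest edge $ab$. For this core, the arrival time of $ab$ in $(L_t)$ equals its arrival time in $(G_t)$. By Lemma 3, each core is charged at most $3(|P|+|Q|)$ times. Summing over cores gives

$$\#\{K_{k,k}\subseteq T\}\le3k\cdot\#\{K_{k,k-1}\subseteq T\}.$$

For a $k$-set $S$, let $c(S)$ be its number of common neighbours in $T$. The last inequality says that

$$\sum_S\left[\binom{c(S)}k-6k\binom{c(S)}{k-1}\right]\le0 .$$

Since $k\ge2$, each bracket is at least $c(S)-C_k$ for a constant $C_k$. Therefore

$$\sum_v\binom{\deg_T(v)}k=\sum_Sc(S)\le C_k\binom nk .$$

By convexity, the average degree of $T$ is $O(n^{1-1/k})$. ∎

## 3. Cells and gates

The rest of the paper proves Theorem 1. The upper bound $\binom n2$ is trivial, so we need only construct a long process.

A *cell system* is a family of five-element sets, called *cells*. Its *graph* is the union of the cliques on its cells. The system is *clean* if

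- any two distinct cells share at most two vertices, and
- every $K_4$ in its graph lies in a cell.

The following is a form of the standard chain lemma [2, 4].

**Lemma 4.** Let $C_1,\dots,C_\tau$ be the cells of a clean system with graph $\Gamma$. Let $e_0,\dots,e_\tau$ be distinct edges such that $C_i$ contains $e_{i-1}$ and $e_i$ and no other $e_j$. Then the $K_5$-process on $\Gamma-\{e_1,\dots,e_\tau\}$ has running time $\tau$.

*Proof.* A copy of $K_5$ minus an edge is the union of two copies of $K_4$ sharing a triangle. By cleanliness, the vertex set of any such copy in $\Gamma$ is a cell. In $\Gamma-\{e_i,\dots,e_\tau\}$, the only cell missing exactly one edge is $C_i$. By induction, round $i$ adds exactly $e_i$. No edge is added to $\Gamma$ itself. ∎

A *gate* is a clean system on five disjoint sets $A_0,B_0,A_1,B_1,W$, called *layers*, such that

- every cell has one vertex in each layer, and
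- for $i=0,1$, every edge between $A_i$ and $B_i$ lies in exactly one cell.

The pairs $(A_0,B_0)$ and $(A_1,B_1)$ are the *ports* of the gate. The cells define a bijection between the edges in one port and the edges in the other.

The main step is to build a gate whose ports have positive density and whose fifth layer is very small.

**Proposition 5.** There is a constant $c>0$ such that, for every sufficiently large $d$, there is a gate with at least $cN^2$ cells and

$$|A_0|=|B_0|=|A_1|=|B_1|=N,\qquad |W|\le2^{-d}N .$$

Here $N=N_d$ satisfies $\log N_d=O(d\log d)$ and $N_{d+1}/N_d=O(d)$.

## 4. Proof of Proposition 5

Throughout this section $d\to\infty$. Put

$$\sigma=10^{13},\quad R=\sigma^2d,\quad L=3R+1,\quad\mathbb G=\mathbb Z_L^d,\quad m=(\sigma/10)^d,\quad N=|\mathbb G|m^2 .$$

The modulus $L$ is odd, and $N$ has the stated growth properties. We write $|\cdot|$ for the Euclidean norm. Integer vectors are reduced modulo $L$ when they are combined with elements of $\mathbb G$.

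We twice use the following estimate. If $\rho_1,\dots,\rho_k\ge1$, then

$$\#\Big\{v\in\mathbb Z^k:\sum_i\frac{v_i^2}{\rho_i^2}\le k\Big\}\le e^k\prod_i\sum_{j\in\mathbb Z}e^{-j^2/\rho_i^2}\le9^k\prod_i\rho_i.\tag{1}$$

The last step holds because each inner sum is at most $1+\rho_i\sqrt\pi\le3\rho_i$.

### 4.1 Shifts that can be recognised

By (1), at most $9^d$ vectors $v\in\mathbb Z^d$ satisfy $|v|^2\le d$. Take a prime $p$ with $9^d<p\le2\cdot9^d$. A uniformly random homomorphism $\mathbb Z^d\to\mathbb Z_p$ vanishes on a given nonzero such vector with probability $1/p$. So some homomorphism vanishes on none of them. Its kernel $\Lambda$ has index at most $p$, and

$$|v|^2>d\quad\text{for all }v\in\Lambda\setminus\{0\}.\tag{2}$$

For large $d$ we have $\sigma^d/(pR)\ge m$. By pigeonhole, there is a set $S\subseteq\{1,\dots,\sigma\}^d$ of size $m$ whose elements have equal norm and lie in one coset of $\Lambda$. For $s,s'\in S$ we have $|s|^2\le R$ and $|s-s'|^2<R$. Reduction modulo $L$ is injective on $S$.

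By pigeonhole again, there is a set $P\subseteq S^2$ with $|P|\ge m^2/(2\sigma^2)$ such that all the numbers $|s_0-s_1|^2$, for $(s_0,s_1)\in P$, lie in one interval of length $d/2$.

Say that $x\in\mathbb G$ *fits* $s\in S$ if $x\cdot s\in\mathbb Z_L$ has an integer representative of absolute value less than $d/16$. A *flag* is a triple $(x,s_0,s_1)$ such that $(s_0,s_1)\in P$ and $x$ fits both $s_0$ and $s_1$.

We count flags. Fix $(s_0,s_1)\in P$, and cover $[0,L)$ by $49\sigma^2$ half-open intervals of length $d/16$. For some two of these intervals, at least $|\mathbb G|/(49\sigma^2)^2$ elements $x$ have $x\cdot s_0$ in the first and $x\cdot s_1$ in the second. Subtracting one such element from all of them gives elements that fit $s_0$ and $s_1$. Hence

$$\text{there are at least }c_1N\text{ flags},\tag{3}$$

where $c_1>0$ is an absolute constant.

**Lemma 6.**

(a) Suppose that $x$ and $x'$ both fit $s\in S$, and that $x+s=x'+s'$ for some $s'\in S$. Then $x=x'$.

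(b) Suppose that $(x,s_0,s_1)$ and $(x',s_0,s_1)$ are flags, and that $(x+s_0)-(x'+s_1)=s_0^*-s_1^*$ for some $(s_0^*,s_1^*)\in P$. Then $x=x'$.

*Proof.* (a) The residue $(x'-x)\cdot s$ has a representative of absolute value less than $d/8$. It is also represented by $(s-s')\cdot s=|s-s'|^2/2$. If $s\ne s'$, this number lies in $(d/2,R/2]$ by (2), which is impossible as $L>3R$. So $s=s'$, and hence $x=x'$.

(b) Put $u=s_0-s_1$ and $u^*=s_0^*-s_1^*$. Both lie in $\Lambda$, and $x'-x=u-u^*$ in $\mathbb G$. The residue $(x'-x)\cdot u$ has a representative of absolute value less than $d/4$. It is also represented by

$$(u-u^*)\cdot u=\tfrac12\big(|u-u^*|^2+|u|^2-|u^*|^2\big).$$

If $u\ne u^*$, this number exceeds $d/4$ by (2) and the choice of $P$. It is at most $2R$ by Cauchy–Schwarz. This is again impossible, so $u=u^*$ and $x=x'$. ∎

### 4.2 A weighted quotient norm

Let $q=\lceil L^{1/5}\rceil$ and $Z=(\mathbb Z^d)^5$. For $z=(z^{(0)},\dots,z^{(4)})\in Z$, define

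$$\pi(z)=\sum_{k=0}^4q^kz^{(k)}\in\mathbb G,\qquad\|z\|^2=|z^{(0)}|^2+\sigma^2\sum_{k=1}^4|z^{(k)}|^2 .$$

We identify $s\in\mathbb Z^d$ with $(s,0,0,0,0)\in Z$. For $g\in\mathbb G$, let

$$\Phi(g)=\min\{\|z\|^2:\pi(z)=g\}.$$

Using five digits will make $\Phi$ concentrated to within $o(d)$. The weights will ensure that a ball of radius $O(\sqrt R)$ contains only $O(\sigma)^d$ lattice points, far fewer than $m^2$.

The minimisation splits into $d$ identical problems, one for each coordinate of $g$. Fix a minimiser in $\mathbb Z^5$ for each element of $\mathbb Z_L$. Since $L$ is odd, we can give opposite elements opposite minimisers. Applying these choices coordinatewise defines a map $\zeta:\mathbb G\to Z$ with

$$\pi(\zeta(g))=g,\qquad\|\zeta(g)\|^2=\Phi(g).$$

Base-$q$ expansion shows that each coordinate of $g$ contributes at most $\beta:=5\sigma^2q^2=O(d^{2/5})$ to $\Phi(g)$.

Let $g$ be uniform in $\mathbb G$, and put $\mu=\mathbb E\,\Phi(g)$. The coordinates of $g$ are independent, so $\Phi(g)$ has variance at most $d\beta^2=o(R^2)$. For $s\in S$, the variable $\zeta(g)^{(0)}\cdot s$ has mean zero and variance at most $\beta R=o(R^2)$. By Chebyshev's inequality,

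$$|\Phi(g)-\mu|\le R\quad\text{and}\quad|\zeta(g)^{(0)}\cdot s|\le R\tag{4}$$

with probability $1-o(1)$, uniformly in $s\in S$. When (4) holds, expanding the square gives $\|\zeta(g)\pm2s\|^2\le\mu+9R$.

A *record* is a pair of flags $\omega=(x,s_0,s_1;\,y,t_0,t_1)$ such that, writing $z=\zeta(x-y)$, we have for all $i,j\in\{0,1\}$

$$\Phi(x+s_i-y-t_j)\ge\mu-R,\qquad\|z+2s_i\|^2\le\mu+9R,\qquad\|z-2t_j\|^2\le\mu+9R.\tag{5}$$

For any fixed $s_0,s_1,t_0,t_1$, condition (5) fails for only $o(|\mathbb G|^2)$ pairs $(x,y)$, uniformly. So (3) shows that there are at least $(c_1^2-o(1))N^2$ records.

Next apply (1) with $k=5d$, taking $\rho_i=5\sigma$ in the first $d$ coordinates and $\rho_i=5$ in the others. It shows that at most $45^{5d}\sigma^d$ points $v\in Z$ satisfy $\|v\|^2\le125R$. Colour $Z$ greedily so that distinct points with such a difference get different colours. Then refine the colouring by residue modulo $2Z$. We obtain a colouring $\psi:Z\to[K]$, with $K=90^{5d}\sigma^d$, such that

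$$\psi(z)=\psi(z')\ \Longrightarrow\ z-z'\in2Z,\ \text{ and either }z=z'\text{ or }\|z-z'\|^2>125R.\tag{6}$$

### 4.3 The gate

Let $A_0,A_1,B_0,B_1$ be disjoint copies of $\mathbb G\times S^2$. We call the $S^2$-component of a vertex its *label*. Let $W=\mathbb G\times[K]$. Then

$$|W|/N=K/m^2=(100\cdot90^5/\sigma)^d\le2^{-d}.$$

Each record $\omega=(x,s_0,s_1;\,y,t_0,t_1)$ gives a cell with vertices

$$\begin{aligned}
a_i(\omega)&=(x+s_i;\ t_0,t_1)\in A_i &&(i=0,1),\\
b_j(\omega)&=(y+t_j;\ s_0,s_1)\in B_j &&(j=0,1),\\
w(\omega)&=\big(x+y,\ \psi(\zeta(x-y))\big)\in W .
\end{aligned}$$

Call an edge between some $A_i$ and some $B_j$ a *cross edge*. A cross edge determines its record: the two labels give all four shifts, and the first components then give $x$ and $y$. So distinct records give distinct cells, and **every cross edge lies in exactly one cell**.

It remains to prove that the system is clean. Below, the entries of a record carry the same primes or stars as the record itself.

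**Claim 1.** *If $w(\omega')=w(\omega'')$ and $a_i(\omega')$ is adjacent to $b_j(\omega'')$, then $(x',y')=(x'',y'')$.*

*Proof.* Put $z'=\zeta(x'-y')$ and $z''=\zeta(x''-y'')$. They have the same colour, so $(z'+z'')/2\in Z$. Since $x'+y'=x''+y''$, we have

$$2(x'-y'')=(x'-y')+(x''-y'')=2\,\pi\big((z'+z'')/2\big).$$

As $L$ is odd, the factor $2$ can be cancelled. Put $\xi=z'+2s_i'$ and $\eta=z''-2t_j''$. Then $(\xi+\eta)/2\in Z$, and

$$\pi\big((\xi+\eta)/2\big)=(x'+s_i')-(y''+t_j'').$$

The right side is the difference of the first components of the ends of a cross edge. Applying (5) to the record of that edge gives $\|(\xi+\eta)/2\|^2\ge\mu-R$. Applying (5) to $\omega'$ and $\omega''$ gives $\|\xi\|^2,\|\eta\|^2\le\mu+9R$. By the parallelogram law,

$$\|\xi-\eta\|^2=2\|\xi\|^2+2\|\eta\|^2-\|\xi+\eta\|^2\le40R.$$

Hence $\|z'-z''\|\le(\sqrt{40}+4)\sqrt R<\sqrt{125R}$, and (6) gives $z'=z''$. So the pairs $(x',y')$ and $(x'',y'')$ have the same difference and the same sum. Since $L$ is odd, they are equal. ∎

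**Claim 2.** *Every triangle containing a cross edge lies in a cell.*

*Proof.* First consider a triangle with vertices $a\in A_i$, $b\in B_j$ and $w\in W$. Choose records $\omega,\omega',\omega''$ whose cells contain $ab$, $aw$, $bw$ respectively. Claim 1 gives $x'=x''$ and $y'=y''$.

The label of $b$ gives $s_i=s_i''$, so $x'=x''$ fits $s_i$. The vertex $a$ gives $x+s_i=x'+s_i'$. By Lemma 6(a), $x=x'$.

Similarly, the label of $a$ gives $t_j=t_j'$, so $y''=y'$ fits $t_j$. The vertex $b$ gives $y+t_j=y''+t_j''$, and Lemma 6(a) gives $y=y''=y'$. Therefore $w(\omega)=w(\omega')=w$, and the triangle lies in the cell of $\omega$.

Now consider a triangle with vertices $a_0\in A_0$, $a_1\in A_1$ and $b\in B_j$. Choose records $\omega,\omega',\omega^*$ whose cells contain $a_0b$, $a_1b$, $a_0a_1$ respectively. The label of $b$ gives $(s_0,s_1)=(s_0',s_1')$. Both $a_0$ and $a_1$ have label $(t_0^*,t_1^*)$, so $(t_0,t_1)=(t_0',t_1')$. The first component of $b$ then gives $y=y'$. Finally,

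$$(x+s_0)-(x'+s_1)=(x^*+s_0^*)-(x^*+s_1^*)=s_0^*-s_1^* .$$

Lemma 6(b) gives $x=x'$. So $\omega=\omega'$, and this cell contains the triangle.

The case of a triangle meeting both $B_0$ and $B_1$ is symmetric. ∎

Every $K_4$ meets four different layers, so it contains a cross edge. By Claim 2, its other two vertices both belong to the unique cell containing that edge. Thus every $K_4$ lies in a cell.

Finally, suppose that the cells of $\omega'$ and $\omega''$ share three vertices. If they share a cross edge, then $\omega'=\omega''$. Otherwise, by symmetry, they share their vertices in $A_0$, $A_1$ and $W$. Then $a_0(\omega')=a_0(\omega'')$ is adjacent to $b_0(\omega'')$, so Claim 1 gives $(x',y')=(x'',y'')$. The shared vertices in $A_0$ and $A_1$ now determine all four shifts. Again $\omega'=\omega''$.

So the system is clean, and Proposition 5 holds with $c=c_1^2/2$. ∎

## 5. Proof of Theorem 1

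We place about $J^2$ copies of the dense gate on $O(J)$ shared layers of size $N$. Each copy needs its own fifth layer, which is affordable because $|W|\le2^{-d}N$. We then join the resulting chains into one.

### 5.1 Wires

**Lemma 7.** Let $|A_0|=N$, $|B_0|=N+1$ and $E\subseteq A_0\times B_0$. There is a gate with at most $Ne^{O(\sqrt{\log N})}$ vertices whose edge set in the port $(A_0,B_0)$ is $E$. Moreover, every $K_4$ lies in a cell even after all edges between $A_0$ and $B_0$ are added to its graph.

*Proof.* Covering $\{-N,\dots,N\}$ by random translates of a Behrend set gives a colouring $\chi$ with $\kappa=e^{O(\sqrt{\log N})}$ colours and no nontrivial monochromatic three-term progression.

Index $A_0$ by $\{0,\dots,N-1\}$ and $B_0$ by $\{0,\dots,N\}$. Let

$$A_1=A_0\times[\kappa],\qquad B_1=B_0\times[\kappa],\qquad W=\{0,\dots,2N\}\times[\kappa].$$

For each $(i,j)\in E$, put $\gamma=\chi(i-j)$ and take the cell

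$$i\in A_0,\quad j\in B_0,\quad(i,\gamma)\in A_1,\quad(j,\gamma)\in B_1,\quad(i+j,\gamma)\in W .$$

Either port edge determines the cell. So do any three of its vertices, since they reveal at least two of $i$, $j$ and $i+j$.

Now add all edges between $A_0$ and $B_0$, and consider a $K_4$. Its vertices in $A_0\cup A_1$ have a common index $i$, and its vertices in $B_0\cup B_1$ have a common index $j$. Its vertices in $A_1\cup B_1\cup W$ have a common colour $\gamma$. It contains an edge of type $A_0B_1$, $A_1B_0$ or $A_1B_1$, so $(i,j)\in E$ and $\chi(i-j)=\gamma$.

If it also contains $(s,\gamma)\in W$, then the edges at this vertex give $\chi(2i-s)=\chi(s-2j)=\gamma$. The progression $2i-s,\ i-j,\ s-2j$ must be trivial, so $s=i+j$. In all cases the $K_4$ lies in the cell of $(i,j)$. ∎

A *wire carrying $E$* consists of two copies of this gate, identified along $A_1$ and $B_1$. It has two *end ports*, which are the copies of $(A_0,B_0)$, and one *middle port*. Two consecutive cells lead from each edge of $E$ in one end port to the corresponding edge in the other.

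### 5.2 Assembly

Let $n$ be large. Let $d$ be maximal with $13\cdot2^{d/2}N_d\le n$, and put

$$N=N_d,\qquad J=\lfloor n/(13N)\rfloor,\qquad h=4J^2 .$$

Since $N_{d+1}/N_d=O(d)$, we have $\lfloor2^{d/2}\rfloor\le J\le2^d$. Also $JN\ge n/26$.

Take the gate of Proposition 5 and add an isolated vertex to each of $B_0$ and $B_1$. Identify $A_0$ with $\mathbb Z_N$ and $B_0$ with $\mathbb Z_{N+1}$. Put $D=\mathbb Z_N\times\mathbb Z_{N+1}$, and let $E\subseteq D$ be the edge set in the port $(A_0,B_0)$. Thus $|E|\ge cN^2$.

**The main line.** Take disjoint layers $X_p$ for $p\in\mathbb Z_{4J}$ and $Y_q$ for $q\in\mathbb Z_{4J+4}$. Each $X_p$ is a fixed copy of $A_{p\bmod2}$, and each $Y_q$ is a fixed copy of $B_{q\bmod2}$. For $0\le k\le h$, let $\Pi_k=(X_k,Y_k)$. These pairs are distinct, because

$$h<\operatorname{lcm}(4J,4J+4)=4J(J+1).$$

For $1\le k\le h$, use the fixed identifications to place a copy of the dense gate on $X_{k-1},X_k,Y_{k-1},Y_k$ and a new layer $W_k$. Call it *gate $k$*. Its ports are $\Pi_{k-1}$ and $\Pi_k$.

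Consecutive gates induce mutually inverse bijections, and $h$ is even. So $h$ consecutive cells lead from each edge of $E$ in $\Pi_0$ to the corresponding edge in $\Pi_h$.

**Hubs and wires.** Take two further ports $\Pi_{\rm in}$ and $\Pi_{\rm out}$, called *hubs*. Each consists of new copies of $\mathbb Z_N$ and $\mathbb Z_{N+1}$. Add the following four wires, each with new middle layers and new $W$-layers.

1. From $\Pi_{\rm in}$ to $\Pi_0$, carrying $E$.
2. From $\Pi_h$ to $\Pi_{\rm out}$, carrying $E$.
3. From $\Pi_{\rm in}$ to $\Pi_{\rm out}$, carrying $D\setminus E$.
4. From $\Pi_{\rm out}$ to $\Pi_{\rm in}$, carrying $D\setminus\{(-1,-1)\}$.

The first three wires preserve indices. Attach the second end of the fourth with both indices shifted by one, so that it leads from $(i,j)$ to $(i+1,j+1)$.

Since $\log N=O(d\log d)$, we have $e^{O(\sqrt{\log N})}=2^{o(d)}=o(J)$. The total number of vertices is therefore at most

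$$(8J+4)(N+1)+4J^22^{-d}N+o(JN)\le(12+o(1))JN\le n .$$

Add isolated vertices to reach exactly $n$.

### 5.3 The assembled system is clean

Call two layers *adjacent* if they belong to a common gate. Here gates include the two halves of each wire.

**Claim 3.** *Two distinct gates share at most two layers. Any four pairwise adjacent layers belong to one gate.*

*Proof.* For layers $X_p,Y_q$, the difference $p-q$ is well defined modulo $4$. In gate $k$, the two ports have difference $0$, the pair $(X_k,Y_{k-1})$ has difference $1$, and the pair $(X_{k-1},Y_k)$ has difference $-1$. Each of the last two pairs determines $k$, because $h<4J(J+1)$. Any three layers of gate $k$ include $W_k$ or one of these two pairs. So two main-line gates share at most two layers.

A gate in a wire shares only its middle port with the other half of that wire. With any other gate it shares at most the layers of its end port. This proves the first assertion.

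Now take four pairwise adjacent layers. If one is a $W$-layer, all four belong to the unique gate containing it. So assume that none is.

Outside its own hub, a hub layer is adjacent only to middle layers and $W$-layers of wires. Every wire has a hub as an end port, so there are no adjacencies between its two end ports. Hence, if our four layers include a middle layer, they form the middle port and one end port of its wire. They then belong to one gate. If they include a hub layer, they must include a middle layer, and the same conclusion holds.

It remains to treat four layers of the form $X_p$ or $Y_q$. Adjacency among the $X$-layers is triangle-free, and so is adjacency among the $Y$-layers. The four layers are therefore $X_{p-1},X_p,Y_{q-1},Y_q$ for some $p,q$. None of $p-q-1$, $p-q$, $p-q+1$ can be $2$ modulo $4$, so $p\equiv q\pmod4$. The adjacent pair $(X_p,Y_{q-1})$ has difference $1$, so it equals $(X_k,Y_{k-1})$ for some $k\in[1,h]$. All four layers belong to gate $k$. ∎

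Next we compare the edges that different gates place between the same two layers.

- Two main-line gates place the same graph there, because the role of each layer is fixed by its parity.
- Wires 1 and 2 place exactly $E$ in $\Pi_0$ and $\Pi_h$, as the main line does.
- The two halves of a wire agree on its middle port.

The only other shared pairs are the hubs. So the assembled graph induces on the five layers of each gate exactly the graph of that gate, apart from extra edges inside a hub. Lemma 7 allows those extra edges.

Every layer is an independent set. By Claim 3, every $K_4$ lies within the layers of one gate, and therefore lies in a cell. Two cells sharing three vertices belong to the same gate, again by Claim 3, and so they are equal. Thus the assembled system is clean.

### 5.4 The chain

Start at the edge $(0,0)$ of $\Pi_{\rm in}$. From an edge $(i,j)$ of $\Pi_{\rm in}$, proceed as follows.

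- If $(i,j)\in E$, follow wire 1, the main line and wire 2.
- If $(i,j)\notin E$, follow wire 3.

Either route reaches the edge $(i,j)$ of $\Pi_{\rm out}$. Stop if $(i,j)=(-1,-1)$. Otherwise follow wire 4 to the edge $(i+1,j+1)$ of $\Pi_{\rm in}$, and repeat.

The element $(1,1)$ generates $D$, and each gate gives a bijection between the edges of its two ports. So this walk uses every cell exactly once and repeats no port edge. Each gate contains exactly two ports of the assembled system. Hence each cell contains exactly two port edges, namely those by which the walk enters and leaves it.

Lemma 4 now applies and gives

$$M_{K_5}(n)\ge h|E|\ge4cJ^2N^2\ge\frac{c}{169}\,n^2$$

for all sufficiently large $n$. This proves Theorem 1. ∎
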